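# Extracting Maximum Flows from Minimum Cuts

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that an algorithm which only finds minimum $s$–$t$ cuts can be turned into one which finds maximum flows, with almost no loss in parallel work or depth. Fix any constant $\delta>0$, and suppose we have a black box that returns $(1+m^{-\delta})$-approximate minimum cuts. Then an exact maximum flow in an $m$-edge directed graph with polynomially bounded capacities can be computed with $O(m^{1+\delta})$ work and $O(m^\delta)$ depth, using calls on graphs with $O(m^{1+\delta})$ edges in total. Consequently, exact maximum flow, exact minimum cut and approximate directed minimum cut have the same work and depth exponents. The existing framework for extracting dual solutions needs a solver for a regularized primal problem. Our reduction uses only the unregularized one.

## 1 Introduction

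We study the best-known pair of dual problems in combinatorial optimization. Let $G=(V,E)$ be a directed graph with integer capacities $u$, a source $s$ and a sink $t$. Consider the bilinear game
$$\psi(x,f)=\sum_{e=(v,w)}f_e(x_v-x_w),\qquad x\in[0,1]^V,\quad x_s=1,\quad x_t=0,\quad 0\le f\le u .$$
Its primal and dual problems amount to minimum cut and maximum flow:
$$\text{minimize }\ u(S\to V\setminus S)\ \text{ over }S\subseteq V\text{ with }s\in S,\ t\notin S, \tag{P}$$
$$\text{maximize }\ \mathrm{val}(f)\ \text{ over feasible }s\text{–}t\text{ flows }f. \tag{D}$$

A maximum flow yields a minimum cut through one reachability computation. A minimum cut, however, determines the flow only on the edges that cross it. The obvious reduction from (D) to (P) fixes the edges one at a time and makes as many consecutive calls as there are edges. Whether cuts are in fact easier than flows is an old question; see, e.g., [PQ82, KS96].

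Carmon, Jambulapati, O'Carroll and Sidford [CJOS24] addressed the corresponding question for general convex-concave games. They obtain an approximate dual solution from logarithmically many calls to a solver for the primal problem *with dual regularization added*. Applying their theorem therefore requires extending a primal algorithm to a larger class of problems. For (P), the regularized problem is no longer a cut problem of comparable size. This leads to our question:

> *Does an unmodified black box for minimum cut suffice to compute a maximum flow at nearly the same cost?*

In the sequential model both problems now take almost-linear time [CKL+22]. In the parallel model we know of no algorithm with almost-linear work and subpolynomial depth for either problem, so a polynomial separation was conceivable. We rule one out, even when the black box returns only approximate cuts.

We state the results in Section 1.1, explain the proof in Section 1.2, and discuss earlier work in Section 1.3.

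### 1.1 Our results

**From cuts to flows.** A *$\xi$-cut oracle* takes a directed network and returns an $s$–$t$ cut whose capacity is at most $1+\xi$ times the minimum. It returns only the set $S$.

**Theorem 1.** *Fix constants $\delta\in(0,1)$ and $c\ge1$. There is a randomized parallel algorithm which, given an $m$-edge directed network with integer capacities at most $m^c$ and an $m^{-\delta}$-cut oracle, computes an exact integral maximum flow with high probability. It has work $O(m^{1+\delta})$ and depth $O(m^\delta)$, counting an oracle call as one step. The networks given to the oracle have capacities $m^{O(1)}$ and $O(m^{1+\delta})$ edges in total.*

**An equivalence.** Let $a\ge1$ and $b\ge0$. Call a problem *$(a,b)$-solvable* if, for every $\delta>0$, it has a randomized algorithm with work $O(m^{a+\delta})$ and depth $O(m^{b+\delta})$ on networks with polynomially bounded capacities.

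**Corollary 2.** *If one of the following problems is $(a,b)$-solvable, then all of them are:*

1. *exact maximum flow in directed graphs;*
2. *exact minimum $s$–$t$ cut in directed graphs;*
3. *exact minimum $s$–$t$ cut in undirected graphs;*
4. *$(1+\xi)$-approximate minimum $s$–$t$ cut in directed graphs, where work and depth may have an additional factor $\mathrm{poly}(1/\xi)$.*

To our knowledge, no such implication from a cut problem to maximum flow was known. The implication from item 4 to item 2 also appears to be new. In particular, an efficient parallel approximation scheme for directed cuts would give efficient parallel algorithms for exact flow and for bipartite matching.

**Scope.** The result is a reduction, so it does not by itself give a faster algorithm. Its overhead is $m^\delta$ rather than polylogarithmic, which is why it is informative in the parallel model and not in the sequential one. We leave open whether constant-factor approximate cuts suffice.

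### 1.2 Overview of the reduction and analysis

The starting point is the key lemma of [CJOS24]. When the dual is regularized, a nearly optimal primal point has a best response close to the dual optimum.

**A first try.** Regularize the flow on every edge by subtracting a convex cost. The primal problem then asks for vertex potentials. If they take $M$ distinct values, it can be written as a cut problem with $M$ copies of each vertex [Ish03, AHO04]. However, a unit of flow pays the cost on every edge of its path. The cost must therefore be small compared with the inverse path length, and $M$ must exceed the path length. The resulting graph can have quadratic size.

**Regularizing only an interface.** We instead regularize a set $T$ of edges that each unit of flow crosses few times. If it crosses about $k$ times, then $M=\mathrm{poly}(k,\log m)$ values suffice. One approximate cut then reveals the flow on all of $T$, with small $\ell_1$ error.

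In an acyclic graph, divide a topological order into $k$ intervals and let $T$ consist of the edges between intervals. Once the flow on $T$ is known, the intervals are independent flow problems of size $O(m/k)$, which we solve recursively. The factor $\mathrm{poly}(k)$ affects only the cut call. The recursive calls have total size $O(m)$, so this factor does not compound over the recursion. The same argument tolerates backward edges of small total capacity.

**General graphs.** The step above gives an approximate flow but needs exact flows in the pieces. Residual graphs, which we use to obtain exact flows, are not acyclic. We therefore transform a general graph into one with little backward capacity, using a directed expander hierarchy. Building the hierarchy itself requires flows. We break this circularity by induction on the additive error: a solver with relative additive error $\theta$ builds a hierarchy good enough for a solver with error $\theta/\sqrt k$.

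### 1.3 Related work

**Dual extraction.** The framework of [CJOS24] assumes a regularized primal oracle and returns an approximate dual solution. Lemma 5 below is a discrete counterpart of their key lemma. We implement its primal oracle with an unregularized cut, apply it to only part of the dual vector, and recover the remaining coordinates by recursion.

**Cuts as a subroutine.** Expressing convex functions of potential differences by cuts in a layered graph is due to Ishikawa [Ish03] and Ahuja, Hochbaum and Orlin [AHO04]. Parametric cuts determine flow values on the edges at the source or sink [GGT89]. Parallel reductions from finding a matching to evaluating one appear in [KUW86, AV20]. These use weighted matching oracles and do not aim to preserve work.

**Parallel maximum flow.** For polynomially bounded capacities, maximum flow is in RNC [KUW86], with large polynomial work. An algorithm with $\tilde O(m+n^{1.5})$ work and $\tilde O(\sqrt n)$ depth on $n$ vertices is given in [BGJV25].

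The closest earlier result is due to Haeupler, Jiang and Saranurak [HJS26]. They reduce exact parallel maximum flow to approximate maximum flow on acyclic graphs, so their oracle must already produce flows. Section 5 follows their strategy of building an acyclic copy of the graph while gradually reducing an additive error. That strategy rests on directed expander hierarchies [BBST24, BBLST25] and the cut-matching game [KRV09, Lou10]; we also use the fake edges of [CGL+20]. We give full proofs of the versions we need. The new ingredient is the extraction of interface flows from cuts in Sections 3 and 4, and the recursion that it permits.

### 1.4 Paper organization

Section 2 fixes notation. Section 3 gives the partial extraction procedure, and Section 4 applies it to nearly acyclic networks. Section 5 treats general networks and proves Theorem 1 and Corollary 2. Three auxiliary lemmas are proved in the appendix.

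## 2 Notation and conventions

**Parameters.** From now on, $N$ is the number of edges of the input to Theorem 1, and we assume that it is sufficiently large. We write $m$ for the number of edges of the network under discussion. Set
$$k=\lceil N^{\delta/8}\rceil,\qquad \xi=k^{-7}\ge N^{-\delta},$$
and let $\mathrm{Cut}$ be a $\xi$-cut oracle. All sizes and capacities are $N^{O(1)}$. Hidden constants may depend on $\delta$ and on other fixed constants, and $\tilde O$ hides powers of $\log N$.

Each randomized step fails with probability $N^{-c'}$, for a constant $c'$ of our choice. There are polynomially many steps, so we assume that none fails.

**Networks.** Parallel edges are allowed. Loops and isolated vertices are discarded. We write $F$ for the maximum flow value, $U=u(E)$ for the total capacity, and $f_T$ for the restriction of $f$ to $T\subseteq E$. Given a linear order of the vertices, an edge is *backward* if its head precedes its tail.

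**Cost.** Arithmetic operations have unit cost. The *volume* of a computation is its work plus the total number of edges in its oracle calls. Its *span* is its depth, with an oracle call counted as one step. A *batch* is a collection of calls made in parallel. Sorting, prefix sums and list ranking take nearly linear work and polylogarithmic depth.

**Two tools.** Both of the following procedures have volume $\tilde O(m)$ and span $\tilde O(1)$, and both are proved in Appendix A. The first uses the shortcutting idea of [AKL+24], and the second is due to Cohen [Coh95].

**Lemma 3 (Walk decomposition).** *Let $f$ be an integral $s$–$t$ flow in a network with no edge entering $s$ or leaving $t$. We can compute an implicit list of at most $m$ walks from $s$ to $t$, with incidence vectors $\chi_p$ and integer amounts $\varphi_p$, such that*
$$\sum_p\varphi_p\chi_p\le f,\qquad \sum_p\varphi_p=\mathrm{val}(f).$$
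*The first and last edge of each walk are explicit. Given integers $\lambda_p\ge0$, we can compute $\sum_p\lambda_p\chi_p$ within the same bounds.*

**Lemma 4 (Rounding).** *A feasible flow with entries in $2^{-r}\mathbb Z$, where $r=O(\log N)$, can be converted into an integral feasible flow of at least the same value.*

## 3 Partial dual extraction

### 3.1 Preliminaries

Fix $T\subseteq E$ and $\eta\in(0,1)$. Define breakpoints
$$b_0=0,\qquad b_j=\lfloor(1+\eta)b_{j-1}\rfloor+1 .$$
Let $J=O(\eta^{-1}\log N)$ be the first positive index with $b_J\ge\max_eu_e$, and put $M=\lceil J/\eta\rceil$.

Replace each $e\in T$ by $J$ parallel *slices*. Slice $j$ has cost $j$ and capacity
$$u_{e,j}=\min(u_e,b_j)-\min(u_e,b_{j-1}).$$
The edges outside $T$ keep their capacities and have cost $0$. Call the edges of this new network *arcs*, and write $u_\rho$ and $c_\rho$ for the capacity and cost of an arc $\rho$. The total cost on $e\in T$ is a discrete version of the entropy regularizer $\eta^{-1}f_e\log f_e$.

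The regularized primal and dual problems are
$$\min_{\substack{x\in\{0,\dots,M\}^V\\ x_s=M,\ x_t=0}} P(x),\qquad P(x)=\sum_{\rho=(v,w)}u_\rho\,(x_v-x_w-c_\rho)_+ , \tag{1}$$
$$\max_{f\text{ feasible}}\ \Big\{M\,\mathrm{val}(f)-\sum_\rho c_\rho f_\rho\Big\}. \tag{2}$$

They have the same optimum, which we call $\mathrm{OPT}$. Indeed, (2) is a minimum-cost circulation problem with an uncapacitated arc from $t$ to $s$ of cost $-M$. Its linear programming dual minimizes $P$ subject to $x_s-x_t\ge M$ and has an integral optimum. Shifting so that $x_t=0$ and clipping to $[0,M]$ does not increase $P$.

### 3.2 The procedure and its guarantee

The *lifted network* has a vertex $(v,\ell)$ for each $v\in V$ and $1\le\ell\le M$. It has two kinds of edges:

- For each arc $\rho=(v,w)$ and each $c_\rho<\ell\le M$, an edge $(v,\ell)\to(w,\ell-c_\rho)$ of capacity $u_\rho$.
- For each $v$ and $\ell<M$, an edge $(v,\ell+1)\to(v,\ell)$ of capacity $2MU+1$.

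All copies of $s$ are merged into the source, and all copies of $t$ into the sink. The lifted network has $O(mJM)$ edges.

> **Algorithm 1: Partial extraction**
>
> 1. Call $\mathrm{Cut}$ on the lifted network to obtain $S$.
> 2. Set $x_v=|\{\ell:(v,\ell)\in S\}|$ for each $v$.
> 3. For each $e=(v,w)\in T$, return the best response $y_e=\sum_{j<x_v-x_w}u_{e,j}$.

**Lemma 5 (Guarantee for Algorithm 1).** *Suppose $\xi\le\eta/M$. Let $Z\ge F$ be such that $\|f_T\|_1\le Z$ for every feasible flow $f$. Then $y$ is integral, $0\le y\le u_T$, and some feasible flow $\hat f$ satisfies*
$$\mathrm{val}(\hat f)\ge F-\eta Z,\qquad \|y-\hat f_T\|_1\le2\eta Z+|T|.$$

The algorithm does not need to know $Z$.

### 3.3 Proof of the guarantee

A cut that contains no edge of the second kind has the form $\{(v,\ell):\ell\le x_v\}$ for some $x$ feasible in (1). It contains the $\ell$-th copy of $\rho=(v,w)$ exactly when $x_w+c_\rho<\ell\le x_v$, so its capacity is $P(x)$. Since $\mathrm{OPT}\le MF\le MU$, the oracle returns a cut of this form, and
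$$P(x)-\mathrm{OPT}\le\xi MF\le\eta Z. \tag{3}$$

Let $\hat f$ solve (2). A maximum flow has cost at most $JZ$. Hence $M\,\mathrm{val}(\hat f)\ge\mathrm{OPT}\ge MF-JZ$, which gives the first claim.

For an arc $\rho=(v,w)$, put $z_\rho=x_v-x_w-c_\rho$. Flow conservation gives $\sum_\rho\hat f_\rho z_\rho=\mathrm{OPT}$. Since each $z_\rho$ is an integer,
$$P(x)-\mathrm{OPT}=\sum_\rho\big(u_\rho(z_\rho)_+-\hat f_\rho z_\rho\big)\ \ge\sum_{z_\rho>0}(u_\rho-\hat f_\rho)+\sum_{z_\rho<0}\hat f_\rho. \tag{4}$$

The vector $y$ fills exactly the slices with $z_\rho>0$. By (3) and (4), its total disagreement with $\hat f$ on slices with $z_\rho\ne0$ is at most $\eta Z$.

Each $e\in T$ has at most one slice $j$ with $z_\rho=0$. An optimal flow fills the slices of an edge in increasing order of cost. So if $\hat f$ uses slice $j$, then $\hat f_e\ge b_{j-1}$, and the flow on that slice is at most
$$b_j-b_{j-1}\le\eta b_{j-1}+1\le\eta\hat f_e+1 .$$
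These slices contribute at most $\eta Z+|T|$ in total. ∎

## 4 Flows in nearly acyclic networks

**Proposition 6.** *There is a procedure $\mathrm{Ordered}$ that takes a network and a linear order of its vertices, and returns an integral feasible flow of value at least*
$$F-(F+B)/k,$$
*where $B$ is the total capacity of the backward edges. It makes one batch of exact maximum flow calls, on networks with $O(1+m/k)$ edges each and $O(m)$ edges in total. Apart from this batch, it has volume $O(mk^7)$ and span $O(k^3)$.*

*Proof.* Delete the edges entering $s$ or leaving $t$, and move $s$ to the front of the order and $t$ to the end. This preserves $F$ and does not increase $B$. The claim is trivial if $F=0$, so assume $F\ge1$.

Set $\eta=1/(13k(k+1))$, and multiply all capacities by a power of two that is at least $m/\eta$. We then have $m\le\eta F$. It suffices to prove the bound for the scaled network, because we can divide the final flow by the same factor and apply Lemma 4.

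**The interface.** Let $p(v)$ be the sum of the degrees of the vertices up to and including $v$. Assign $v$ to interval $\lceil k\,p(v)/(2m)\rceil$. Within an interval, the vertices other than the first have total degree at most $2m/k$. So each interval has $O(1+m/k)$ vertices and internal edges. Let $T$ consist of the edges between different intervals and the edges incident to $s$ or $t$.

Consider any feasible flow. At each of the at most $k-1$ boundaries between intervals, the forward flow equals the flow value plus the backward flow, so it is at most $F+B$. The backward edges carry at most $B$ in total, and the edges at $s$ and $t$ carry at most $2F$. We may therefore take $Z=(k+1)(F+B)$ in Lemma 5.

Here $J=\tilde O(k^2)$ and $M=\tilde O(k^4)$. Hence $\xi\le\eta/M$, and the lifted network has $\tilde O(mk^6)$ edges. Algorithm 1 returns $y$ with
$$d:=\|y-\hat f_T\|_1\le3\eta Z .$$

**The pieces.** For $v\ne s,t$, let $\alpha_v$ be the sum of $y_e$ over the edges of $T$ entering $v$, and let $\beta_v$ be the sum over those leaving $v$. For each interval, form a network from its edges outside $T$. Add a new source with an edge of capacity $\alpha_v$ to each $v$, and a new sink with an edge of capacity $\beta_v$ from each $v$. Solve these networks exactly in one batch.

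Define $\hat\alpha$ and $\hat\beta$ in the same way from $\hat f_T$. With these capacities, the restriction of $\hat f$ would saturate all source edges, so the flow values would sum to $\|\hat\alpha\|_1$. Changing a capacity changes a maximum flow value by at most the same amount. Also $\|\alpha-\hat\alpha\|_1\le d$ and $\|\beta-\hat\beta\|_1\le d$. The computed values therefore sum to at least
$$\|\hat\alpha\|_1-2d\ge\|\alpha\|_1-3d .$$
Thus at most $3d$ units of the supply $\alpha$ remain unused.

**Gluing.** Combine $y$ with the flows in the pieces. At each vertex $v$, add a dummy edge $v\to t$ carrying its unused supply and a dummy edge $s\to v$ carrying its unmet demand. The result is an integral $s$–$t$ flow. Apply Lemma 3, and keep the walks whose first and last edges are both real. These walks contain no dummy edge, so they form a feasible flow.

The real edges leaving $s$ carry at least $\mathrm{val}(\hat f)-d$, and the dummy edges entering $t$ carry at most $3d$. The value we keep is therefore at least
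$$\mathrm{val}(\hat f)-4d\ \ge\ F-13\eta Z\ =\ F-(F+B)/k. \qquad ∎$$

## 5 Flows in general networks

In this section, calls to $\mathrm{Ordered}$ are counted like oracle calls until the proof of Theorem 1. We use an integer parameter $K=\lceil N^{\nu}\rceil$, where $\nu\in(0,\delta/100]$ is a constant chosen later.

A *$\theta$-solver* is a procedure that, on any network, returns an integral feasible flow of value at least $F-\theta U$. Returning the zero flow is a $1$-solver. We show how to turn a $\theta$-solver into a $\theta/\sqrt k$-solver.

### 5.1 Decomposing around a set of edges

We use a weighted form of the directed cut-matching game. Let $\mu$ be a vector of positive integer weights on a set $X$, with total $2W$. Round $r$ of the game proceeds as follows.

1. Draw a uniform $z\in\{\pm1\}^X$, and sort $X$ by the entries of $Q_{r-1}\cdots Q_1z$.
2. Let $\mu^-$ consist of the first $W$ units of weight in this order, and put $\mu^+=\mu-\mu^-$.
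3. An adversary either stops the game or supplies a matrix $\pi_r$. This matrix is the sum of two nonnegative matrices, one with row and column sums $(\mu^-,\mu^+)$ and one with row and column sums $(\mu^+,\mu^-)$.
4. Set $Q_r=\tfrac12\big(I+\mathrm{diag}(\mu)^{-1}\pi_r\big)$.

Each $Q_r$ is a stochastic matrix that preserves $\mu$. The following lemma is proved in Appendix B.

**Lemma 7 (Mixing).** *For some $R=O(\log^2N)$, with high probability either the game stops within $R$ rounds, or $Q=Q_R\cdots Q_1$ satisfies $Q_{vw}\le1.1\,\mu_w/(2W)$ for all $v,w$.*

Given $Y\subseteq E$, let $\mu(v)$ be twice the total capacity of the edges of $Y$ incident to $v$. Thus $\mu(V)=4u(Y)$.

**Lemma 8 (Decomposition).** *Given $Y\subseteq E$ and a $\theta$-solver, we can compute an ordered partition of $V$, a set of good vertices, and a set $Y'\subseteq E$ with the following properties.*

*(a) $Y'$ contains every edge from a part to an earlier part, and every edge of $Y$ with an endpoint that is not good. Moreover,*
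$$u(Y')\le u(Y)/K+10K^4\theta U .$$

*(b) Let $\lambda\ge1$ be an integer. Let $\alpha,\beta$ be integer vectors supported on good vertices, with $0\le\alpha,\beta\le\lambda\mu$ and $\alpha(C)=\beta(C)$ for every part $C$. Then we can compute an integral vector $g$ with net outflow $\alpha-\beta$ and $0\le g\le\tilde O(\lambda K^2)\,u$. This takes volume $\tilde O(m)$ and span $\tilde O(1)$, including calls to $\mathrm{Ordered}$.*

*The construction makes $\tilde O(K^2)$ batches of calls to the solver, each batch having $O(m)$ edges. Its remaining volume is $\tilde O(K^2m)$, and its remaining span is $\tilde O(K^2)$.*

*Proof.* Put $\zeta=K^{-2}$. Start with the single part $V$, and process all unfinished parts in parallel as follows.

**Processing a part.** For a part $C$, write $U_C$ for the total capacity of $G[C]$ and put $W=\mu(C)/2$. If
$$\theta\big(K^2U_C+\mu(C)\big)\ge\zeta W,$$
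we *abandon* $C$: it is finished, and none of its vertices is good. Summing over the abandoned parts, their total weight is at most $2\theta\zeta^{-1}(K^2U+4U)\le10K^4\theta U$.

Otherwise, play the game on the support of $\mu$ in $C$. In each round, form a network on $G[C]$ with capacities $K^2u$, source edges of capacities $\mu^-$, and sink edges of capacities $\mu^+$. Form a second network with $\mu^-$ and $\mu^+$ exchanged. Run the solver on both. Because $C$ was not abandoned, its additive error is less than $\zeta W$.

*Case 1: both values are at least $(1-2\zeta)W$.* Apply Lemma 3 to the two flows. Each walk, without its first and last edge, joins some $v$ to some $w$ in $G[C]$. Add its amount to $\pi_r(v,w)$, and call this a *real* transition. Complete $\pi_r$ by pairing the leftover source and sink weight in any fixed order, and call these transitions *fake*. The fake transitions have total weight at most $4\zeta W$. The matrix $\pi_r$ has $O(|C|+|E(G[C])|)$ nonzero entries.

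*Case 2: one value is smaller.* By symmetry, say that it is the first. The maximum flow in that network is then less than $(1-\zeta)W$. Since $\xi\le\zeta/2$, a call to $\mathrm{Cut}$ gives $S\subseteq C$ with
$$\mu^-(C\setminus S)+\mu^+(S)+K^2u(S\to C\setminus S)\le(1-\zeta/2)W .$$
Using $\mu^-(C)=\mu^+(C)=W$, we obtain
$$K^2u(S\to C\setminus S)+\zeta W/2\ \le\ \min\{\mu(S),\mu(C\setminus S)\}. \tag{5}$$
Stop the game, and replace $C$ by the two parts $C\setminus S$ and $S$, in this order.

A part is finished if it is abandoned or completes $R$ rounds. By (5), each new part has weight at most $(1-\zeta/4)\mu(C)$. There are therefore $\tilde O(K^2)$ generations of parts, which gives the cost bounds.

Charge the edges from $S$ to $C\setminus S$ to the lighter side of the split. A vertex lies on the lighter side $O(\log N)$ times. By (5), the edges from a part to an earlier part have total capacity $\tilde O(K^{-2})\,u(Y)$.

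**Good vertices.** Suppose $C$ completes $R$ rounds. Consider the $R$-step random walk with transition matrices $Q_R,\dots,Q_1$, started from the distribution $\mu/(2W)$. This distribution is preserved at every step. Each step is fake with probability at most $\zeta$, so the walk uses a fake transition with probability at most $R\zeta$.

Let $Q'\le Q$ be the product obtained by deleting the fake transitions. Call a vertex $v$ of positive weight *good* if
$$\sum_wQ'_{vw}\ge0.9\qquad\text{and}\qquad\sum_w\mu_wQ'_{wv}\ge0.9\,\mu_v .$$
These quantities are computed by $O(R)$ sparse matrix-vector products. By Markov's inequality, the vertices of $C$ that are not good have weight at most $20R\zeta\,\mu(C)$.

Let $Y'$ consist of exactly the edges listed in (a). Then
$$u(Y')\le\tilde O(K^{-2})\,u(Y)+10K^4\theta U,$$
which proves (a).

**Routing.** We treat the parts separately. For a part $C$ that completed the game, form a layered acyclic network with $2R$ steps, corresponding to $Q_R,\dots,Q_1$ taken twice. In each step, a vertex $v$ has an edge to its next copy of capacity $\lambda\mu_v$. Each real transition gives an edge whose capacity is $\lambda$ times its amount. Attach the supplies $\alpha$ to the first layer and the demands $\beta$ to the last, and put $A=\alpha(C)$.

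We claim that this network has a flow of value at least $0.7A$. Consider the stationary walk with total mass $2\lambda W$. Its flow on trajectories without fake transitions respects the capacities.

In the first half, scale the trajectories starting at $v$ by $\alpha_v/(\lambda\mu_v)\le1$. They deliver
$$p_w=\sum_v\alpha_vQ'_{vw}$$
units to the middle copy of $w$. In the second half, scale the trajectories ending at $v$ by $\beta_v/(\lambda\mu_v)\le1$. They take
$$q_w=\sum_v\mu_wQ'_{wv}\,\beta_v/\mu_v$$
units from the middle copy of $w$.

By goodness, each of $p$ and $q$ sums to at least $0.9A$. By Lemma 7, both $p_w$ and $q_w$ are at most $1.1A\mu_w/(2W)$. Hence
$$\sum_w\min(p_w,q_w)\ge(0.9+0.9-1.1)A=0.7A .$$
Joining the two halves at the middle layer proves the claim.

The layered network has no backward edges, so $\mathrm{Ordered}$ routes at least $0.35A$ units. The leftover supplies and demands are integral and again satisfy the hypotheses. After $O(\log N)$ repetitions, nothing is left.

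Finally, use Lemma 3 to replace each real transition by its walk in $G[C]$. The walks of one round together use each edge at most $2K^2$ times its capacity. This proves (b). ∎

### 5.2 The shortcut network

Let $L=\lceil\log_K(1/\theta)\rceil$. This is a constant for each $\theta$ that we use. Set $Y_0=E$. For $0\le i<L$, apply Lemma 8 to $Y_i$, obtaining weights $\mu_i$, an ordered partition $\mathcal P_i$, good vertices, and the set $Y_{i+1}$. Then
$$u(Y_L)\le UK^{-L}+20K^4\theta U\le21K^4\theta U. \tag{6}$$

For $X\subseteq V$, we define acyclic networks $D_i[X]$. In each of them, every $v\in X$ has a designated entry copy $v^{\rm in}$ and exit copy $v^{\rm out}$. The network $D_0[X]$ has vertex set $X$ and no edges, and $v^{\rm in}=v^{\rm out}=v$.

To build $D_{i+1}[X]$, go through the parts $C$ of $\mathcal P_i$ in order. For each nonempty $X\cap C$, list a first copy of $D_i[X\cap C]$, then a new *hub* vertex, and then a second copy of $D_i[X\cap C]$. Subscripts $1$ and $2$ distinguish the two copies. Add the following edges:

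- For each $v\in X\cap C$, an edge $v_1^{\rm out}\to v_2^{\rm in}$ of capacity $U$.
- For each $v\in X\cap C$ that is good at level $i$, an edge from $v_1^{\rm out}$ to the hub and an edge from the hub to $v_2^{\rm in}$. Both have capacity $\mu_i(v)$.
- For each edge $e=(v,w)$ of $G[X]$ from a part to a later part, a copy $v_2^{\rm out}\to w_1^{\rm in}$ of capacity $u_e$.

The entry and exit copies of $v$ in $D_{i+1}[X]$ are $v_1^{\rm in}$ and $v_2^{\rm out}$. The listing is a topological order.

The *shortcut network* $D$ is $D_L[V]$ together with an edge $v^{\rm out}\to w^{\rm in}$ of capacity $u_e$ for each $e=(v,w)\in Y_L$. Its source is $s^{\rm in}$ and its sink is $t^{\rm out}$. It has $O(2^Lm)=O(m)$ edges, and its backward capacity is at most $u(Y_L)$.

**Lemma 9.** *The maximum flow value of $D$ is at least $F$. Conversely, an integral feasible flow in $D$ can be converted into an integral $s$–$t$ flow $g$ in $G$ of the same value, with $g\le\kappa u$. Here $\kappa=\tilde O(K^2)$ is a fixed power of two. The conversion takes volume $\tilde O(m)$ and span $\tilde O(1)$.*

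*Proof.* We show by induction on $i$ that every simple path $\Gamma$ from $v$ to $w$ in $G[X]$ that avoids $Y_i$ has an image path from $v^{\rm in}$ to $w^{\rm out}$ in $D_i[X]$ with three properties:

- It visits only hubs and copies of vertices of $\Gamma$.
- It uses a copy of an edge $e$ only if $e\in\Gamma$.
- It uses a level-$j$ hub edge at a vertex only if $\Gamma$ contains an edge of $Y_j$ incident to that vertex.

For $i=0$, the path is a single vertex. Now let $\Gamma$ avoid $Y_{i+1}$. By Lemma 8(a), it visits the parts of $\mathcal P_i$ in increasing order, and its edges between parts have copies in $D_{i+1}[X]$.

Consider the segment of $\Gamma$ inside one part. If the segment avoids $Y_i$, take its image in the first copy, and then cross the second copy using the image of its final vertex.

Otherwise, let $v'$ be the tail of the segment's first edge in $Y_i$, and let $w'$ be the head of its last edge in $Y_i$. Both vertices are good, since these edges are not in $Y_{i+1}$. Take the image of the prefix ending at $v'$ in the first copy, pass through the hub, and take the image of the suffix starting at $w'$ in the second copy. This completes the induction.

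Decompose a maximum flow of $G$ into simple paths. Split each path at its edges in $Y_L$, and join the images of the resulting segments. The segments of a path are vertex-disjoint, so its image uses each edge of $D$ at most once. A copy of $e$ then carries at most $u_e$, a level-$j$ hub edge at $v$ carries at most $\mu_j(v)$, and every other edge carries at most $F\le U$. This proves the first claim.

For the converse, identify all copies of each vertex. Each edge of $G$ has at most $2^L+1$ copies. At level $i$, let $\alpha_v$ be the total flow from copies of $v$ into hubs, and let $\beta_v$ be the total flow from hubs into copies of $v$. Both vectors are supported on good vertices and bounded by $2^L\mu_i$. Conservation at the hubs gives $\alpha(C)=\beta(C)$ for every $C\in\mathcal P_i$. Replace the flow through the hubs at each of the $L$ levels by the routing from Lemma 8(b). ∎

### 5.3 The resulting algorithm and guarantee

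> **Algorithm 2: Improving a $\theta$-solver**
>
> Start with $f=0$, and repeat $O(\kappa\log N)$ times:
>
> 1. Use the $\theta$-solver to build the shortcut network of the residual network of $f$.
> 2. Run $\mathrm{Ordered}$ on the shortcut network.
> 3. Convert the result by Lemma 9, divide it by $\kappa$, and round it by Lemma 4.
> 4. Augment $f$ by this flow.

**Proposition 10.** *Fix constants $c',\gamma>0$. On networks whose size and capacities are at most $N^{c'}$, an exact maximum flow can be computed with volume $O(mN^\gamma)$ and span $O(N^\gamma)$, using calls to $\mathrm{Cut}$ and $\mathrm{Ordered}$. Each call has $\tilde O(m)$ edges and capacities $N^{O(1)}$.*

*Proof.* A residual network has at most $2m$ edges and total capacity $U$. Let $F'$ be its maximum flow value. By Proposition 6, Lemma 9 and (6), an iteration of Algorithm 2 increases $\mathrm{val}(f)$ by at least
$$\frac1\kappa\Big(\frac{F'}2-\frac{21K^4\theta U}{k}\Big),$$
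and it never decreases $\mathrm{val}(f)$.

While $F'\ge84K^4\theta U/k$, this increase is at least $F'/(4\kappa)$. Since $F'$ is an integer, the algorithm ends with
$$F'\le84K^4\theta U/k\le\theta U/\sqrt k .$$
The last inequality uses $\nu\le\delta/100$. So Algorithm 2 is a $\theta/\sqrt k$-solver.

Starting from the $1$-solver, apply this improvement $q$ times, where $q$ is chosen so that $k^{q/2}>N^{2c'}\ge U$. The constant $q$ depends only on $c'$ and $\delta$. The final solver has error less than one, so it is exact.

Algorithm 2 makes $\tilde O(K^4)$ batches of calls to the previous solver, each batch having $O(m)$ edges. Its remaining volume is $\tilde O(K^4m)$ and its remaining span is $\tilde O(K^4)$. The final solver therefore has volume $\tilde O(K^{4q}m)$ and span $\tilde O(K^{4q})$. Choose $\nu=\min\{\gamma/(5q),\,\delta/100\}$.

Each of the $q$ levels increases the size of a network by at most a constant factor, and its capacities by at most a polynomial factor. This gives the bounds on individual calls. ∎

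**Proof of Theorem 1.** We prove the following statement by induction on $i\ge1$.

> For all constants $c',\gamma>0$, exact maximum flow on networks with $m\le k^i\log^{c'}N$ edges and capacities at most $N^{c'}$ can be computed with volume $O(mk^7N^\gamma)$ and span $O(k^7N^\gamma)$, using only calls to $\mathrm{Cut}$.

For $i=1$, use a sequential $O(m^3)$-time algorithm.

For $i>1$, apply Proposition 10 with $\gamma/2$, and implement $\mathrm{Ordered}$ by Proposition 6. Apart from their exact flow calls, the calls to $\mathrm{Ordered}$ have total volume $O(mk^7N^{\gamma/2})$. The exact flow calls have $\tilde O(k^{i-1})$ edges each and capacities $N^{O(1)}$. They have $O(mN^{\gamma/2})$ edges in total, and at most $O(N^{\gamma/2})$ of them lie on any chain of dependent operations. Answer them using the statement for $i-1$, with $\gamma/2$ and a larger $c'$. This gives the claimed volume and span.

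Finally, take $i=\lceil8/\delta\rceil$ and $\gamma=\delta/8$. Then $N\le k^i$ and $k^7N^\gamma=O(N^\delta)$. ∎

**Proof of Corollary 2.**

*(4 ⇒ 1).* Fix a cut algorithm, and apply Theorem 1 with a sufficiently small $\delta$. Answer the calls with fewer than $m^\delta$ edges sequentially. The remaining calls have capacities polynomial in their own size, so the cut algorithm applies to them. Its failure probability is reduced by running $O(\log m)$ copies and keeping the best cut. Since $a\ge1$, the total work is at most $m^{a+O(\delta)}$ times the slack in the cut algorithm's bound, and likewise the depth is at most $m^{b+O(\delta)}$ times that slack.

*(1 ⇒ 2).* Compute a maximum flow. Give capacity $|V|$ to every edge with positive residual capacity, and join each vertex to a new sink by a unit edge. A maximum flow from $s$ saturates exactly the unit edges of the vertices reachable from $s$ in the residual network. These vertices form a minimum cut.

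*(2 ⇒ 3) and (2 ⇒ 4).* These are immediate.

*(3 ⇒ 2).* Let $\bar u(S)$ be the capacity of the cut $S$ with directions ignored, and let $d_v$ be the capacity leaving $v$ minus the capacity entering $v$. Then
$$2u(S\to V\setminus S)=\bar u(S)+\sum_{v\in S}d_v .$$
Up to an additive constant, the last sum is represented by undirected edges. Join $v$ to $t$ with capacity $d_v$ when $d_v>0$, and to $s$ with capacity $-d_v$ when $d_v<0$. ∎

## References

- [AHO04] R. Ahuja, D. Hochbaum, J. Orlin. A cut-based algorithm for the nonlinear dual of the minimum cost network flow problem. *Algorithmica*, 2004.
- [AKL+24] A. Agarwal, S. Khanna, H. Li, P. Patil, C. Wang, N. White, P. Zhong. Parallel approximate maximum flows in near-linear work and polylogarithmic depth. SODA 2024.
- [AV20] N. Anari, V. Vazirani. Matching is as easy as the decision problem, in the NC model. ITCS 2020.
- [BBLST25] A. Bernstein, J. Blikstad, J. Li, T. Saranurak, T.-W. Tu. Combinatorial maximum flow via weighted push-relabel on shortcut graphs. FOCS 2025.
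- [BBST24] A. Bernstein, J. Blikstad, T. Saranurak, T.-W. Tu. Maximum flow by augmenting paths in $n^{2+o(1)}$ time. FOCS 2024.
- [BGJV25] J. van den Brand, H. Gholizadeh, Y. Jiang, T. de Vos. Parallel minimum cost flow in near-linear work and square root depth for dense instances. SPAA 2025.
- [CGL+20] J. Chuzhoy, Y. Gao, J. Li, D. Nanongkai, R. Peng, T. Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. FOCS 2020.
- [CJOS24] Y. Carmon, A. Jambulapati, L. O'Carroll, A. Sidford. Extracting dual solutions via primal optimizers. arXiv:2412.02949, 2024.
- [CKL+22] L. Chen, R. Kyng, Y. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
- [Coh95] E. Cohen. Approximate max-flow on small depth networks. *SIAM J. Comput.*, 1995.
- [GGT89] G. Gallo, M. Grigoriadis, R. Tarjan. A fast parametric maximum flow algorithm and applications. *SIAM J. Comput.*, 1989.
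- [HJS26] B. Haeupler, Y. Jiang, T. Saranurak. DAG projections: reducing distance and flow problems to DAGs. 2026.
- [Ish03] H. Ishikawa. Exact optimization for Markov random fields with convex priors. *IEEE TPAMI*, 2003.
- [KRV09] R. Khandekar, S. Rao, U. Vazirani. Graph partitioning using single commodity flows. *J. ACM*, 2009.
- [KS96] D. Karger, C. Stein. A new approach to the minimum cut problem. *J. ACM*, 1996.
- [KUW86] R. Karp, E. Upfal, A. Wigderson. Constructing a perfect matching is in Random NC. *Combinatorica*, 1986.
- [Lou10] A. Louis. Cut-matching games on directed graphs. 2010.
- [PQ82] J.-C. Picard, M. Queyranne. Selected applications of minimum cuts in networks. *INFOR*, 1982.

## A Deferred proofs from Section 2

**Proof of Lemma 3.** We maintain an integral flow on a multigraph whose edges represent walks in the original graph. In each round, color every vertex other than $s$ and $t$ red or blue, independently and uniformly. The vertices $s$ and $t$ are always blue.

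At a red vertex $v$, consider the edges entering from blue vertices, with total flow $I$, and the edges leaving to blue vertices, with total flow $O$. Lay the first group out as consecutive subintervals of $[0,I)$, and the second as consecutive subintervals of $[0,O)$. Overlay the two partitions.

Each piece in $[0,\min(I,O))$ belongs to one incoming and one outgoing edge. Replace it by a single edge that bypasses $v$. Each remaining piece is a leftover amount on one old edge. Delete all loops.

An edge is processed by at most one red vertex, and the overlay has no more pieces than there were edges. So the number of edges never increases. Flow conservation and the flow value are preserved.

Let $h_v$ be the flow entering $v$. If $v$ is red, then $h_v$ decreases by $\min(I,O)\ge IO/h_v$. Any two neighbors of $v$, equal or not, are both blue with probability at least $1/4$. Hence $\mathbb E[IO]\ge h_v^2/4$. No $h_v$ increases, so $\sum_{v\ne s,t}h_v$ decreases in expectation by at least one eighth of its value.

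This sum is a nonnegative integer. It therefore vanishes after $O(\log N)$ rounds with high probability, and only edges from $s$ to $t$ remain.

Each edge records its at most two parents in the preceding round, as well as its first and last original edge. To compute $\sum_p\lambda_p\chi_p$, pass through the rounds in reverse and add each edge's coefficient to its parents. ∎

**Proof of Lemma 4.** Add an edge from $t$ to $s$ carrying the flow value, which gives a circulation. Consider the edges whose flow is an odd multiple of $2^{-r}$. With directions ignored, every vertex has even degree in this subgraph.

Pair these edges at each vertex, and use list ranking to obtain oriented closed trails. Push $2^{-r}$ units around each trail. If a trail contains the added edge, orient it so that the flow on that edge increases.

All entries now lie in $2^{-(r-1)}\mathbb Z$. They remain feasible because the bounds are integers. Repeat until $r=0$. ∎

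## B Deferred proof from Section 5

**Proof of Lemma 7.** Put $\bar\mu=\mu/(2W)$. Let $p_v$ be row $v$ of $Q_{r-1}\cdots Q_1$, and define
$$\Phi=\sum_v\mu_v\|p_v-\bar\mu\|_2^2 .$$
Stationarity gives $\sum_v\bar\mu_vp_v=\bar\mu$.

After round $r$, row $v$ is the average of $(p_v+p_w)/2$ over $w$, with weights $\pi_r(v,w)/\mu_v$. Both marginals of $\pi_r$ equal $\mu$. Jensen's inequality and the parallelogram identity therefore show that the new potential satisfies
$$\Phi'\le\Phi-\frac14\sum_{v,w}\pi_r(v,w)\,\|p_v-p_w\|_2^2. \tag{7}$$

Let $g_v=\langle p_v,z\rangle$ and $\bar g=\langle\bar\mu,z\rangle$. Let $\tau$ be the weighted median of $g$ at which $\mu$ is split. Every pair in the support of $\pi_r$ lies on opposite sides of $\tau$, so
$$\sum_{v,w}\pi_r(v,w)(g_v-g_w)^2\ \ge\ 2\sum_v\mu_v(g_v-\tau)^2\ \ge\ 2\sum_v\mu_v(g_v-\bar g)^2. \tag{8}$$
The last sum has expectation $\Phi$ over $z$, and it is always at most $|X|\Phi$.

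By Hoeffding's inequality, with probability at least $1-1/(2|X|)$ all pairs satisfy
$$(g_v-g_w)^2\le O(\log N)\,\|p_v-p_w\|_2^2 .$$
This event accounts for at least $\Phi/2$ of the expectation above. Combining it with (7) and (8) gives
$$\mathbb E\,\Phi'\le\big(1-\Omega(1/\log N)\big)\,\Phi$$
for every choice of the adversary. If the game stops, set $\Phi'=0$; the inequality still holds.

Initially $\Phi\le N^{O(1)}$. By Markov's inequality, after $O(\log^2N)$ rounds we have $\Phi\le(20W)^{-2}$ with high probability. Since all weights are at least one, a game that has not stopped then satisfies
$$|Q_{vw}-\bar\mu_w|\le\frac1{20W}\le0.1\,\bar\mu_w$$
for all $v$ and $w$. ∎
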